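\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ex}{\operatorname{ex}}

\title{The Ramsey number of even and mixed-parity cycles\\ in many colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Write $R_k(C_n)$ for the least $N$ such that every $k$-colouring of the edges of $K_N$ has a monochromatic cycle of length $n$. For even $n$, this number is known to be close to $kn$ when $n$ is enormous compared with $k$, and to be superlinear in $k$ when $n$ is fixed. We locate the change in behaviour. As $k\to\infty$, we prove that
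$$R_k(C_n)=(1+o(1))kn\qquad\text{for all even } n\ge C\log k/\log\log k,$$
and this range is best possible up to the value of $C$. We also find asymptotics for cycles of mixed parity in an unbounded number of colours.

Both results come from a new extremal theorem, which shows that every graph on $N$ vertices with large average degree $d$ has cycles of all even lengths between $C\log N/\log d$ and $(1-o(1))d$. It also shows that the Tur\'an number of an even cycle $C_n$ is $(1+o(1))nN/2$ whenever $C\log N/\log\log N\le n=o(N)$.
\end{abstract}

Given graphs $G_1,\dots,G_k$, let $R(G_1,\dots,G_k)$ be the least $N$ for which every colouring of the edges of $K_N$ with colours $1,\dots,k$ has, for some $i$, a copy of $G_i$ in colour $i$. We write $R_k(G)$ when all the $G_i$ equal $G$. This paper concerns cycles, with a number of colours that is allowed to grow.

The subject goes back to Bondy and Erd\H{o}s~\cite{BE}, and much is known for three colours and long cycles. The odd case was settled asymptotically by \L uczak~\cite{Lu} and exactly by Kohayakawa, Simonovits and Skokan~\cite{KSS}. Figaj and \L uczak~\cite{FL1,FL2} found the asymptotics for the other parities, and Benevides and Skokan~\cite{BeSk} proved that $R_3(C_n)=2n$ for large even $n$. Ferguson~\cite{Fe} obtained exact values for mixed parity. For instance, if $n\ge m$ are even, $\ell$ is odd, and all three are large and of comparable size, then
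$$R(C_n,C_m,C_\ell)=\max\{2n+m-3,\ \tfrac12n+\tfrac12m+\ell-2\}.$$

For fixed $k$ and large odd $n$, Jenssen and Skokan~\cite{JS} proved that $R_k(C_n)=2^{k-1}(n-1)+1$. For even $n$, \L uczak, Simonovits and Skokan~\cite{LSS} showed that $R_k(C_n)\le kn+o(n)$. After improvements in~\cite{Sa,DJR}, Knierim and Su~\cite{KS} reached $(k-\frac12+o(1))n$ for $k\ge4$. All these upper bounds use the Regularity Lemma, so they apply only when $n$ is extremely large in terms of $k$.

Some such condition is needed, since Erd\H{o}s and Graham~\cite{EGr} showed that $R_k(C_n)$ is superlinear in $k$ when $n$ is a fixed even number. Between the two regimes, the known upper bounds come from the Tur\'an number $\ex(N,C_n)$. Bondy and Simonovits~\cite{BoSi} proved that this is $O(nN^{1+2/n})$, and Verstra\"ete~\cite{Ve} obtained $4(n-2)N^{1+2/n}$. The later improvements in~\cite{Pi,BJ} are aimed at the case where $N$ is very large compared with $n$. These bounds give $R_k(C_n)=O(kn)$ only for $n=\Omega(\log k)$, and even there they lose a constant factor.

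Our main result gives the asymptotic value of $R_k(C_n)$ down to the shortest length, up to a constant factor, at which a linear formula can hold.

\begin{thA}
There is an absolute constant $C$ such that, for every $k\ge2$ and every even $n\ge4$,
$$\max\Big\{(k-1)(n-2),\ \tfrac14k^{1+1/(n-2)}\Big\}<R_k(C_n)\le k(n+n^{0.999})+k^{1+C/n}.$$
Consequently, as $k\to\infty$ with $n$ even,
\begin{itemize}
\item[(i)] $R_k(C_n)=(1+o(1))kn$ if $n\ge 2C\log k/\log\log k$;
\item[(ii)] $R_k(C_n)/(kn)\to\infty$ if $n\le(1-\varepsilon)\log k/\log\log k$ for a fixed $\varepsilon>0$.
\end{itemize}
\end{thA}

The new part is the upper bound. It rests on Theorem~B, stated in Section~\ref{s:B}, which says that in this range the Erd\H{o}s--Gallai bound for cycles of length \emph{at least} $n$ holds asymptotically for cycles of length \emph{exactly} $n$. The same theorem lets us treat mixed parity. Here and throughout, $c=10^{-6}$.

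\begin{thC}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $n_1\ge\dots\ge n_a\ge4$ be even, let $m_1,\dots,m_b$ be odd, where $b\ge0$, and put $S=n_1+\dots+n_a$. Suppose that
$$n_1+m_1+\dots+m_b\le\delta S,\qquad 2S\le n_a^{cn_a},\qquad m_j\ge b^2/\delta\ \text{ for all } j.$$
Then
$$(1-\varepsilon)2^bS\le R(C_{n_1},\dots,C_{n_a},C_{m_1},\dots,C_{m_b})\le(1+\varepsilon)2^bS.$$
\end{thC}

For example, take $a$ cycles of even length $n$ and $b$ cycles of length $n+1$. Their Ramsey number is $(1+o(1))2^ban$ whenever $a\to\infty$, $b=o(a)$, $b=o(\sqrt n)$ and $n$ is at least a suitable constant times $\log a/\log\log a$.

These results are asymptotic. They do not improve the second-order term for fixed $k$, and they determine neither the best $C$ nor the exponent of $k$ for fixed even $n$. They also say nothing new when all the cycles are odd. For fixed odd $n\ge5$, the bounds in~\cite{ACJMR,St} remain far apart.

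\section{Lower bounds}\label{s:low}

The lower bounds come from known constructions, which we include for completeness.

The first is essentially due to Sun, Yang, Xu and Li~\cite{SYXL}. Let $n_1\ge\dots\ge n_a$ be even. For $2\le i\le a$, take disjoint sets $P_i,Q_i$ of size $\frac12n_i-1$, and give colour $1$ to all edges inside $P_i\cup Q_i$. For $i<j$, give colour $i$ to the edges between $P_i$ and $P_j$ and between $Q_i$ and $Q_j$. Give colour $j$ to the edges between $P_i$ and $Q_j$ and between $Q_i$ and $P_j$.

Every component in colour $1$ has fewer than $n_1$ vertices. For $i\ge2$, colour $i$ forms two vertex-disjoint complete bipartite graphs, one with $P_i$ as a class and one with $Q_i$ as a class. So it has no cycle longer than $n_i-2$.

Joining two copies of a colouring by a new colour doubles the number of vertices, and the new colour has no odd cycle~\cite{BE}. Doing this $b$ times gives
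\begin{equation}\label{e:low}
R(C_{n_1},\dots,C_{n_a},C_{m_1},\dots,C_{m_b})>2^b\sum_{i=2}^a(n_i-2)
\end{equation}
for any odd $m_1,\dots,m_b$. In particular, $R_k(C_n)>(k-1)(n-2)$ for even $n$.

For short cycles, colour the edges of $K_N$ with $k$ colours uniformly at random. Each $n$-cycle is monochromatic with probability $k^{1-n}$, and it shares an edge with at most $nN^{n-2}$ cycles of length $n$, itself included. By the Local Lemma~\cite{EL}, some colouring has no monochromatic $C_n$ if $e\,nN^{n-2}k^{1-n}\le1$. Since $(en)^{1/(n-2)}<4$ for $n\ge4$, this gives $R_k(C_n)>\frac14k^{1+1/(n-2)}$.

\section{Key steps in the proof}

We must find a cycle of a prescribed even length $n$ in a graph whose average degree is only slightly above $n$. The Erd\H{o}s--Gallai theorem supplies a cycle of length at least $n$, but gives no further control. For dense graphs, \L uczak's method~\cite{Lu} recovers this control from regular pairs. Our graphs may have $n^{cn}$ vertices, so we need a substitute.

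The substitute is a \emph{hub}: a small subgraph in which any two vertices are joined by many paths of every admissible length from $6$ to $n^{0.9}$. Keevash, Long and Skokan~\cite{KLS} used similar subgraphs, under the same name, to determine cycle-complete Ramsey numbers in an analogous range, and we take the idea from them. We find hubs in Section~\ref{s:hubs}, by combining the chorded-cycle argument of~\cite{BoSi,Ve} with rotations~\cite{Po} and dependent random choice~\cite{FS}.

A few vertices of huge degree may lie in many dense parts of the graph, so we allow our hubs to overlap. In Section~\ref{s:clusters}, we group them into \emph{clusters}. An even cycle of length at most $n/2$ through many hubs can be stretched to length exactly $n$. We use this twice: to show that each cluster has few hubs, and to show that the clusters are almost vertex-disjoint.

In Section~\ref{s:inside}, we work inside one cluster and set aside a random set of vertices. This set can close a path of length slightly below $n$ into a cycle of length exactly $n$. So the rest of the cluster has no long cycle at all, and the Erd\H{o}s--Gallai theorem applies to it. Theorems~A and~C are deduced in Sections~\ref{s:A} and~\ref{s:C}.

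\section{Definitions and notation}

Logarithms are natural. We write $|G|$ and $e(G)$ for the numbers of vertices and edges of $G$. The length of a path is its number of edges. A \emph{chorded cycle} is a cycle together with one chord, and its length is that of the cycle. The \emph{layers} from a vertex $x$ are the sets $L_i$ of vertices at distance $i$ from $x$.

We use three standard facts without comment. Every graph has a bipartite subgraph with at least half of its edges. A graph of average degree $d$ has a connected subgraph of minimum degree at least $d/2$. A binomial variable with mean $\mu$ is below $\mu/2$ with probability at most $e^{-\mu/8}$.

In the next two definitions and in Sections~\ref{s:hubs}--\ref{s:inside}, $n$ is even and larger than an absolute constant, and $s=n^{0.9}$.

\begin{definition}
A \emph{hub} in $G$ is a non-empty bipartite subgraph $H$, with classes $A(H)$ and $B(H)$, that has at most $2n$ vertices, minimum degree at least $s$, and the following property.

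Let $u,v\in V(H)$ be distinct and let $X\subseteq V(H)\setminus\{u,v\}$ with $|X|\le s$. Let $6\le j\le s$, where $j$ is even if $u,v$ lie in the same class and odd otherwise. Then $H-X$ contains a path of length $j$ from $u$ to $v$.
\end{definition}

In particular, a hub has diameter at most $7$.

\begin{definition}
A vertex $v$ is \emph{attached} to a hub $H$ if $G$ contains $\lceil n^{0.4}\rceil$ paths from $v$ to $A(H)$ that are disjoint apart from $v$ and all have the same length $\lambda(v,H)\in\{6,7,8\}$. We fix one such family, and call its members \emph{attachment paths}.
\end{definition}

Suppose that $v$ is attached to both $H$ and $H'$. Two attachment paths that meet only in $v$ then form a path from $A(H)$ to $A(H')$ of length $\lambda(v,H)+\lambda(v,H')\le16$. We call it a \emph{bridge through $v$}. A bridge through $v$ can be chosen to avoid any given $n^{0.35}$ vertices other than $v$.

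\section{The extremal result}\label{s:B}

Our technical result says that a $C_n$-free graph is close to a disjoint union of graphs with no long cycle.

\begin{thB}
There exists $n_0$ such that the following holds for every even $n\ge n_0$. If $G$ is a $C_n$-free graph on $N\le n^{cn}$ vertices, then $G$ has subgraphs $F_1,\dots,F_r$ such that
\begin{itemize}
\item[(i)] no $F_i$ contains a cycle of length at least $n$;
\item[(ii)] $|F_1|+\dots+|F_r|\le(1+n^{-0.09})N$;
\item[(iii)] all but at most $n^{0.996}N$ edges of $G$ lie in some $F_i$.
\end{itemize}
Furthermore, $G$ has average degree at most $n+n^{0.999}$.
\end{thB}

\begin{corollary}\label{c:int}
Let $C_0=2/c$.
\begin{itemize}
\item[(i)] For all sufficiently large $d$, every graph on $N$ vertices with average degree $d$ has a cycle of each even length between $C_0\log N/\log d$ and $d-d^{0.999}$.
\item[(ii)] If $n$ is even and $C_0\log N/\log\log N\le n=o(N)$, then $\ex(N,C_n)=(1+o(1))nN/2$.
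\end{itemize}
\end{corollary}

In (i), complete graphs show that the upper end is asymptotically sharp, and graphs of large girth show that the lower end has the right order. In (ii), deleting an edge from each $n$-cycle of a random graph gives $\ex(N,C_n)\ge\frac14N^{1+1/(n-1)}$ for $N\ge4$. So the formula fails for $n\le(1-\varepsilon)\log N/\log\log N$.

Two earlier results are close to (i). Gao, Huo, Liu and Ma~\cite{GHLM} found the optimal number of consecutive even cycle lengths under a minimum degree condition. Liu and Montgomery~\cite{LM} found all even lengths in $[\log^8L,L]$ for some $L\ge d/(10\log^{12}d)$. Neither result prescribes where the interval lies.

\section{Tools}\label{s:tools}

We quote three results.

\begin{theorem}[\cite{EGa}]\label{t:EG}
For $n\ge3$, a graph on $N\geq1$ vertices with no cycle of length at least $n$ has at most $\frac12(n-1)(N-1)$ edges.
\end{theorem}

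\begin{theorem}[\cite{BoSi}]\label{t:BS}
For every even $n\ge4$ and every $N$, we have $\ex(N,C_n)\le50nN^{1+2/n}$.
\end{theorem}

\begin{lemma}[\cite{BoSi,Ve}]\label{l:AB}
Let $H$ be a chorded cycle and let $(A,B)$ be a partition of $V(H)$ into non-empty sets. Unless $H$ is bipartite with classes $A$ and $B$, it contains a path from $A$ to $B$ of every length $1,\dots,|H|-1$.
\end{lemma}

The following consequence is standard.

\begin{lemma}\label{l:layers}
Let $G$ be $C_n$-free, let $L_0,L_1,\dots$ be the layers from some vertex, and let $i<n/2$.
\begin{itemize}
\item[(i)] If $n$ is even and $G$ is bipartite, then $G[L_i\cup L_{i+1}]$ has no chorded cycle of length at least $n$.
\item[(ii)] If $n$ is odd, then $G[L_i]$ has no chorded cycle of length at least $n$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $H$ is such a chorded cycle, and fix a breadth-first search tree. Let $y$ be the deepest common ancestor of $V(H)\cap L_i$. Then $y\in L_{i-r}$ with $1\le r\le i$. Let $A$ be the non-empty set of vertices of $V(H)\cap L_i$ lying in one branch below $y$, and let $B=V(H)\setminus A$. By the choice of $y$, the set $B$ meets $L_i$.

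It suffices to find a path in $H$ of length $n-2r$ from $A$ to $B\cap L_i$, since the tree paths to $y$ complete it to a $C_n$. Note that $1\le n-2r<|H|$.

In (i), $B$ meets both layers, so $(A,B)$ is not the bipartition of $H$. Lemma~\ref{l:AB} gives a path of length $n-2r$ from $A$ to $B$. This length is even, so the path ends in $L_i$. In (ii), Lemma~\ref{l:AB} gives the path unless $(A,B)$ is the bipartition of $H$. In that case, any path of odd length $n-2r$ along the cycle will do.
\end{proof}

The next lemma finds two consecutive layers that span many edges.

\begin{lemma}\label{l:grow}
Let $F$ be a graph with at most $M$ vertices and minimum degree at least $D>0$. Suppose that $f:V(F)\to\{0,1,2,\dots\}$ takes the value $0$ and changes by at most $1$ along each edge. Then, for every integer $t\ge1$, there is $j<t$ such that $f^{-1}(\{j,j+1\})$ induces a subgraph of average degree at least $D/(2M^{1/t})$.
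\end{lemma}

\begin{proof}
Let $b_i$ be the number of vertices with $f\le i$. Since $b_0\ge1$ and $b_t\le M$, some $i<t$ has $b_{i+1}\le M^{1/t}b_i$. The vertices with $f\le i+1$ span at least $Db_i/2\ge Db_{i+1}/(2M^{1/t})$ edges. Each of these edges lies inside $f^{-1}(\{j,j+1\})$ for some $j\le i$, and each vertex lies in at most two such sets. The lemma follows by averaging.
\end{proof}

The last lemma will let us close a path through a breadth-first search tree.

\begin{lemma}\label{l:sub}
Let $K,m\ge1$ be integers. Let $P$ be a path that lies in $K$ consecutive layers and has at least $5^Km$ marked edges. Then $P$ has a subpath of even length with at least $m$ marked edges, whose ends lie in the same layer and which meets no earlier layer.
\end{lemma}

\begin{proof}
We use induction on $K$. Cut $P$ into five consecutive segments, each with at least $5^{K-1}m$ marked edges. If some segment misses the first of the $K$ layers, apply induction to it. Otherwise, choose a vertex of that layer on each of the first, third and fifth segments. Two of these three vertices are at even distance along $P$, and the subpath between them contains a whole segment.
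\end{proof}

\section{Proof of the extremal result -- Part I -- Hubs}\label{s:hubs}

\begin{lemma}\label{l:hub}
Every $C_n$-free graph with at most $n^{cn}$ vertices and average degree at least $n^{0.995}$ contains a hub.
\end{lemma}

\begin{proof}
Pass to a connected bipartite subgraph of minimum degree at least $n^{0.995}/4$. Apply Lemma~\ref{l:grow} to it, with $f$ the distance from any vertex, $M=n^{cn}$ and $t=n/2-1$. As $M^{1/t}\le n^{3c}$, some $L_j\cup L_{j+1}$ with $j<t$ contains a subgraph $F$ of minimum degree at least $D=\lceil n^{0.99}\rceil$. By Lemma~\ref{l:layers}(i), $F$ has no chorded cycle of length at least $n$.

Let $v_1\dots v_m$ be a longest path in $F$. Let $Z$ consist of its last $n-1$ vertices, or of all of them if $m<n$. Every neighbour of $v_m$ lies on the path, and the earliest one closes a chorded cycle. So every neighbour of $v_m$ lies in $Z$.

If $v_i$ is such a neighbour, then $v_1\dots v_iv_mv_{m-1}\dots v_{i+1}$ is a longest path with the same set $Z$. So every neighbour of $v_{i+1}$ also lies in $Z$. The vertices $v_{i+1}$ arising in this way are all in the same class of $F$. We therefore have disjoint sets $X$ and $Y$, with $|X|=D$ and $|Y|\le n$, such that every vertex of $X$ has at least $D$ neighbours in $Y$. Add isolated dummy vertices so that $|Y|=n$.

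Put $\rho=D/n\ge n^{-0.01}$ and $\tau=\rho^6/200$, so that $\tau n\ge10s$. Call a pair in $X$ \emph{poor} if it has fewer than $2\tau n$ common neighbours in $Y$. Choose $y\in Y$ uniformly at random, let $A_0$ be its neighbourhood in $X$, and let $q$ be the number of poor pairs in $A_0$. Then $\mathbb E|A_0|\ge\rho^2n$ and $\mathbb Eq\le\tau n^2$. Hence some $y$ satisfies $|A_0|-\rho^2q/(2\tau n)\ge\rho^2n/2$. For this $y$,
$$|A_0|\ge\rho^2n/2\qquad\text{and}\qquad q\le2\tau n^2/\rho^2.$$

Start with $A=A_0$ and $B=Y$. At any time, call a pair in $A$ \emph{weak} if it has fewer than $\tau n$ common neighbours in $B$. For as long as possible, delete
\begin{itemize}
\item a vertex of $B$ with fewer than $\tau n$ neighbours in $A$; or
\item a vertex of $A$ that lies in at least $|A_0|/4$ weak pairs.
\end{itemize}
A deletion from $B$ removes a common neighbour from at most $\tau^2n^2/2$ pairs, and there are at most $n$ such deletions. A pair that is not poor must lose more than $\tau n$ common neighbours to become weak. So at most $q+\tau n^2/2\le3\tau n^2/\rho^2$ pairs are ever weak. A deletion from $A$ destroys at least $\rho^2n/8$ of these pairs. The number of deletions from $A$ is therefore at most $24\tau n/\rho^4\le|A_0|/4$.

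Let $H$ be the final bipartite graph on $A\cup B$. For any distinct $a,a'\in A$, at least $|A_0|/4-2\ge10s$ vertices $a''\in A$ form a weak pair with neither of them. In particular, $H$ has minimum degree at least $\tau n\ge10s$. It also contains a path $a\,b\,a''\,b'\,a'$ whose interior avoids any given $2s$ vertices.

Finally, let $u,v$, a length $j$ and a set to be avoided be as in the definition of a hub. Greedily grow disjoint paths from $u$ and $v$ that avoid this set, have total length $j-4$ and both end in $A$. The parity condition and $j\ge6$ allow this. Joining their ends by a path of length $4$ as above shows that $H$ is a hub.
\end{proof}

\begin{lemma}\label{l:att}
If hubs $H'$ and $H$ share more than $n^{0.5}$ vertices, then every vertex of $H'$ is attached to $H$. In particular, every vertex of a hub is attached to that hub.
\end{lemma}

\begin{proof}
Let $v\in V(H')$. We build $3\lceil n^{0.4}\rceil$ paths from $v$ to $A(H)$, disjoint apart from $v$, one at a time. Fewer than $n^{0.5}$ vertices are ever used, so there is always an unused common vertex $w\ne v$. Join $v$ to $w$ by a path of length $6$ or $7$ in $H'$ through unused vertices. If $w\notin A(H)$, add an edge of $H$ from $w$ to a further unused vertex. At least a third of the resulting paths have the same length.
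\end{proof}

\section{Proof of the extremal result -- Part II -- Clusters}\label{s:clusters}

Let $G$ be as in Theorem~B. Call an edge \emph{thick} if it lies in a hub, and \emph{thin} otherwise. The thin edges form a graph with no hub. By Lemma~\ref{l:hub},
\begin{equation}\label{e:thin}
G\text{ has fewer than }\tfrac12n^{0.995}N\text{ thin edges.}
\end{equation}

We build a family $\cH$ of hubs greedily. Suppose there is a thick edge such that no member of $\cH$ has both its ends attached to it. Then we add a hub containing that edge. By Lemma~\ref{l:att}, the new hub shares at most $n^{0.5}$ vertices with each earlier member, and the same edge is never used again. The final family therefore satisfies
\begin{itemize}
\item[(H1)] $|\cH|\le N^2$;
\item[(H2)] any two members of $\cH$ share at most $n^{0.5}$ vertices;
\item[(H3)] for every thick edge, some member of $\cH$ has both its ends attached to it.
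\end{itemize}

\begin{claim}\label{c:stretch}
Let $m=\lceil n^{0.15}\rceil$. There is no even cycle $Q$ of length at most $n/2$ with the following property: $Q$ has distinct edges $e_1,\dots,e_m$ lying in distinct members $H_1,\dots,H_m$ of $\cH$, and each $H_i$ contains at most $n^{0.5}$ vertices of $Q$.
\end{claim}

\begin{proof}
Suppose that $Q$ exists. The number $n-|Q|$ is even and lies between $n/2$ and $n$. So it is a sum of even integers $d_1,\dots,d_m\in[6,s-1]$. For each $i$ in turn, replace $e_i$ by a path in $H_i$ of length $d_i+1$ with the same ends, avoiding the rest of the current cycle. By (H2), at most $(m+1)n^{0.5}\le s$ vertices of $H_i$ have to be avoided, so this is possible. The result is a $C_n$, a contradiction.
\end{proof}

Call two members of $\cH$ \emph{linked} if at least $n^{0.3}$ vertices are attached to both. The \emph{clusters} are the components of the graph on $\cH$ formed by the linked pairs. For a cluster $\cC$, let $V_\cC$ be the set of vertices attached to some member of $\cC$. By (H3), every thick edge lies inside some $V_\cC$.

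\begin{claim}\label{c:size}
Every cluster has fewer than $n^{0.2}$ members.
\end{claim}

\begin{proof}
Otherwise, there is a tree $T$ of linked pairs on $L=\lceil n^{0.2}\rceil$ members. For each edge $HH'$ of $T$, at least $n^{0.3}/2$ of the vertices $v$ attached to both hubs give the same parity of $\lambda(v,H)+\lambda(v,H')$. So we may greedily choose, for every edge of $T$, two bridges whose lengths have the same parity. We can make all these bridges disjoint, as they use at most $34L$ vertices.

Walk around $T$, crossing each edge twice, once by each of its bridges. At every visit to a hub $H$, we arrive and leave at distinct vertices of $A(H)$. Join these by a path of length $6$ in $H$ through new vertices. This gives an even cycle of length at most $44L$ that contains a path in each of the $L$ hubs, contrary to Claim~\ref{c:stretch}.
\end{proof}

\begin{claim}\label{c:disj}
We have $\sum_\cC|V_\cC|\le(1+n^{-0.09})N$.
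\end{claim}

\begin{proof}
Let $W=\sum_\cC|V_\cC|$, and let $k(v)$ be the number of clusters $\cC$ with $v\in V_\cC$. In each of these clusters, choose one member to which $v$ is attached. Form $\lfloor k(v)/2\rfloor$ disjoint pairs from the chosen members.

Let $\Gamma$ be the simple graph on $\cH$ consisting of all pairs formed in this way, and label each edge with one vertex that produced it. Edges with the same label form a matching. The ends of an edge of $\Gamma$ lie in different clusters, so fewer than $n^{0.3}$ vertices produce that edge. Hence
$$W\le N+2\sum_v\lfloor k(v)/2\rfloor\le N+2n^{0.3}e(\Gamma).$$
Each $V_\cC$ contains the vertices of a hub, so $|V_\cC|\ge s$. With Claim~\ref{c:size}, this gives $|\cH|\le n^{-0.7}W$. If $e(\Gamma)\le n^{0.3}|\cH|$, then $W\le N+2n^{-0.1}W$, and the claim follows. So we may suppose that $\Gamma$ has a connected subgraph $\Gamma'$ of minimum degree at least $n^{0.3}$. We derive a contradiction.

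Fix a vertex $x$ of some hub in $\Gamma'$. For $H\in V(\Gamma')$, let $d(H)$ be the distance in $G$ from $x$ to $V(H)$. If $HH'$ is an edge of $\Gamma'$, then $|d(H)-d(H')|\le7+16$. So Lemma~\ref{l:grow} applies to $\Gamma'$ with
$$f(H)=\lfloor d(H)/30\rfloor,\qquad M=N^2,\qquad t=\lfloor n/1000\rfloor.$$
Here $M^{1/t}\le n^{3000c}=n^{0.003}$. We obtain $j<t$ and a subgraph of $\Gamma'$, of minimum degree at least $n^{0.25}$, in which every hub $H$ satisfies $30j\le d(H)<30j+60$.

In this subgraph, greedily choose a path $H_0H_1\dots H_L$, where $L=\lceil n^{0.2}\rceil$, whose edges have distinct labels $v_1,\dots,v_L$. This is possible because each label appears at most once at each hub. Choose disjoint bridges, the $i$th going from $A(H_{i-1})$ to $A(H_i)$ through $v_i$. For $1\le i<L$, join the $i$th bridge to the next by a path of length $6$ in $H_i$ through new vertices, and mark one edge of this path.

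We obtain a path $P$ in $G$ of length at most $22L$, with $L-1$ marked edges in distinct hubs. Every vertex of $P$ is within distance $8$ of some $H_i$. So its distance from $x$ lies in $[30j-8,30j+74]$. Thus $P$ lies in at most $100$ consecutive layers from $x$, all of index at most $n/10$.

By Lemma~\ref{l:sub}, $P$ has a subpath $P'$ of even length with at least $\lceil n^{0.15}\rceil$ marked edges, whose ends lie in the same layer and which meets no earlier layer. Join these ends to their deepest common ancestor in a breadth-first search tree from $x$. The two tree paths have equal length and meet $P'$ only in its ends. We obtain an even cycle $Q$ of length at most $22L+n/5\le n/2$.

A hub meets at most $8$ layers, so it contains at most $16$ vertices of the two tree paths. It therefore contains at most $22L+17\le n^{0.5}$ vertices of $Q$. This contradicts Claim~\ref{c:stretch}.
\end{proof}

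\section{Proof of the extremal result -- Part III -- Inside a cluster}\label{s:inside}

\begin{claim}\label{c:inside}
For every cluster $\cC$, the graph $G[V_\cC]$ has a subgraph $F_\cC$ that has no cycle of length at least $n$ and contains all but at most $9n^{0.995}|V_\cC|$ of its edges.
\end{claim}

\begin{proof}
Fix a rooted spanning tree $T$ of linked pairs in $\cC$, and greedily choose disjoint bridges, one for each edge of $T$. Let $U$ be their vertex set. By Claim~\ref{c:size}, $|U|\le17n^{0.2}$.

For each $v\in V_\cC$, fix a member $H(v)\in\cC$ to which $v$ is attached. Let $\pi(v)$ be the sum, modulo $2$, of $\lambda(v,H(v))$ and the lengths of the bridges on the path in $T$ from $H(v)$ to the root.

Form a set $R$ by including each vertex of $G$ independently with probability $p=n^{-0.005}$. Call $v\in V_\cC$ \emph{good} if $v\notin R\cup U$ and at least $n^{0.3}$ of its attachment paths to $H(v)$ lie in $R\cup\{v\}$. Let $F_\cC$ be the subgraph induced by the good vertices.

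The number of attachment paths from $v$ that lie in $R\cup\{v\}$ is binomial, with mean at least $n^{0.4}p^8=n^{0.36}$. So a vertex of $V_\cC\setminus U$ fails to be good with probability at most $2p$. By Markov's inequality, with probability at least $1/2$,
\begin{equation}\label{e:loss}
e(G[V_\cC])-e(F_\cC)\le8p\,e(G[V_\cC])+17n^{0.2}|V_\cC|.
\end{equation}

Let $H\in\cC$, let $a,a'\in A(H)$ be distinct and let $j\in\{6,8\}$. Then $H$ contains at least $s/8$ internally disjoint paths of length $j$ from $a$ to $a'$. Each has its interior in $R$ with probability at least $p^7$. There are only polynomially many choices of $H,a,a',j$. So, with probability $1-o(1)$, at least $n^{0.8}$ of these paths have their interior in $R$ for every such choice. With probability $1-o(1)$, we also have $|A(H)\cap R|\ge n^{0.8}$ for every $H\in\cC$. Fix $R$ satisfying these two conditions and~\eqref{e:loss}.

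Every even integer $j\ge12$ is a sum of $6$s and $8$s. Concatenating the paths above through vertices of $A(H)\cap R$ therefore gives the following.
\begin{itemize}
\item[(R)] Let $H\in\cC$, let $a,a'\in A(H)$ be distinct, and let $j=6$ or let $j\in[12,n^{0.4}]$ be even. Then there is a path of length $j$ from $a$ to $a'$ whose interior lies in $R$ and avoids any given $n^{0.5}$ vertices.
\end{itemize}

Suppose that $F_\cC$ has a cycle of length at least $n$, and put $j_0=n-\lceil n^{0.3}\rceil$. We claim that this cycle contains a path $P$, with ends $u,v$ and length $j\in\{j_0,j_0+1\}$, such that $j+\pi(u)+\pi(v)$ is even. Indeed, call an edge $xy$ \emph{level} if $\pi(x)=\pi(y)$. Then $j+\pi(u)+\pi(v)$ has the same parity as the number of level edges on $P$. If the cycle has no level edge, any path will do. Otherwise, take a path of length $j_0+1$ that ends in a level edge, and delete that edge if necessary.

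Since $u$ and $v$ are good, we may choose attachment paths from $u$ to $A(H(u))$ and from $v$ to $A(H(v))$ that are disjoint from each other and from $U$, and lie in $R$ apart from $u$ and $v$. Add the bridges on the path in $T$ from $H(u)$ to $H(v)$. As $P$ avoids $R\cup U$, these pieces meet $P$ only in $u$ and $v$.

To complete a cycle, it remains to join two distinct vertices of $A(H)$ in each hub $H$ on this path in $T$. Use (R) with length $6$ in every such hub other than $H(u)$. The total length so far is congruent to $j+\pi(u)+\pi(v)$ modulo $2$, so it is even. It lies between $j_0$ and $j_0+17+22n^{0.2}$. It therefore falls short of $n$ by an even number in $[12,n^{0.4}]$. A last use of (R), in $H(u)$, gives a $C_n$, a contradiction.

So $F_\cC$ has no cycle of length at least $n$, and $e(F_\cC)\le\frac12n|V_\cC|$ by Theorem~\ref{t:EG}. Now~\eqref{e:loss} gives $e(G[V_\cC])\le n|V_\cC|$. Hence the right-hand side of~\eqref{e:loss} is at most $9n^{0.995}|V_\cC|$.
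\end{proof}

We take the graphs $F_\cC$ as the subgraphs in Theorem~B. Claims~\ref{c:inside} and~\ref{c:disj} give (i) and (ii). Every thick edge lies inside some $V_\cC$. So, by~\eqref{e:thin} and these two claims, the number of edges in no $F_\cC$ is at most
$$\tfrac12n^{0.995}N+9n^{0.995}(1+n^{-0.09})N\le n^{0.996}N,$$
which is (iii). Finally, Theorem~\ref{t:EG} gives
$$2e(G)\le n(1+n^{-0.09})N+2n^{0.996}N\le(n+n^{0.999})N.$$
This completes the proof of Theorem~B.\qed

\begin{proof}[Proof of Corollary~\ref{c:int}]
(i) Let $n$ be an even integer in the stated interval. If $n>\sqrt d$, then $n^{cn}\ge d^{cn/2}\ge N$ and $n+n^{0.999}<d$, so Theorem~B gives a $C_n$. If $n\le\sqrt d$, then $N^{2/n}\le d^{1/4}$ and so $100nN^{2/n}<d$. In this case, Theorem~\ref{t:BS} gives a $C_n$.

(ii) For large $N$, we have $n\log n\ge\frac12C_0\log N$, that is, $N\le n^{cn}$. Theorem~B gives the upper bound. The complete bipartite graph with classes of sizes $\frac12n-1$ and $N-\frac12n+1$ gives the lower bound.
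\end{proof}

\section{Proof of the main result -- Part I -- Even cycles}\label{s:A}

The lower bounds in Theorem~A were proved in Section~\ref{s:low}. For the upper bound, note that every $k$-colouring of $K_N$ has a colour class of average degree at least $(N-1)/k$. We may assume that $n_0$ is so large that $3n\le n^{cn/2}$ for all $n\ge n_0$.

Suppose first that $n\ge n_0$ and $k\le n^{cn/2}$. Put $N=\lfloor k(n+n^{0.999})\rfloor+2$, so that $N\le3kn\le n^{cn}$. Some colour class has average degree above $n+n^{0.999}$, so it contains a $C_n$ by Theorem~B. Since $k^{1+C/n}\ge2$, this gives the required bound.

Otherwise, $n<n_0$ or $k>n^{cn/2}$. In either case, $n\le k^{C_1/n}$ for an absolute constant $C_1$. Suppose that $K_N$ has a $k$-colouring with no monochromatic $C_n$. Theorem~\ref{t:BS} gives $N-1\le100knN^{2/n}$, and so $N^{1-2/n}\le101kn\le kn^5$. Hence
$$N\le(kn^5)^{1+4/n}\le k^{(1+5C_1/n)(1+4/n)}\le k^{1+C/n},$$
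where $C=10C_1+4$. This proves the upper bound in all cases.

If $n\ge2C\log k/\log\log k$, then $n\to\infty$ and $k^{C/n}\le\sqrt{\log k}=o(n)$, which gives (i). If $n\le(1-\varepsilon)\log k/\log\log k$, then $k^{1/(n-2)}\ge(\log k)^{1+\varepsilon}$, which gives (ii). This completes the proof of Theorem~A.\qed

\section{Proof of the main result -- Part II -- Mixed parity}\label{s:C}

An odd colour can be made sparse at the cost of about half the vertices. We show this by growing balls, as in~\cite{EFRS,ACJMR}.

\begin{lemma}\label{l:odd}
Let $m=2t+1\ge3$ and $0<D\le M$, and let $G$ be a $C_m$-free graph with at most $M$ vertices. Then there is a set $U$ with
$$|U|\ge\tfrac12(D/M)^{1/t}|G|$$
such that every subgraph of $G[U]$ has average degree at most $2(D+m)$.
\end{lemma}

\begin{proof}
Repeat the following step while the remaining graph has a vertex $x$ of degree at least $D$. Let $B_i$ be the ball of radius $i$ about $x$ in the remaining graph. Since $|B_1|\ge D$, some $1\le i\le t$ has $|B_{i+1}|\le(M/D)^{1/t}|B_i|$. Add to $U$ either the even layers of $B_i$ or the odd layers, whichever contain more vertices. Then delete $B_{i+1}$.

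When no such $x$ is left, add all remaining vertices to $U$. Then $U$ has the required size.

Every component of $G[U]$ either has maximum degree below $D$ or lies in a single layer of index at most $t$. By Lemma~\ref{l:layers}(ii), such a layer has no chorded cycle of length at least $m$. So it has no subgraph of minimum degree at least $m$, since the end of a longest path in that subgraph would close such a cycle. Thus every subgraph of $G[U]$ has a vertex of degree below $D+m$, and the bound follows.
\end{proof}

We now prove Theorem~C. We may assume that $\varepsilon<1$ and that $\delta$ is sufficiently small. Since $n_a^{cn_a}\ge S\ge1/\delta$, the length $n_a$ tends to infinity as $\delta\to0$. In particular, $n_a\ge n_0$. The lower bound follows from~\eqref{e:low}, because
$$\sum_{i=2}^a(n_i-2)\ge(1-\delta-2/n_a)S.$$

For the upper bound, let $N=\lfloor(1+\varepsilon)2^bS\rfloor$, and suppose that some colouring of $K_N$ has none of the specified cycles. If $b\ge1$, apply Lemma~\ref{l:odd} to each odd colour in turn, each time inside the set obtained so far, with $M=N$ and $D=\delta S/b$. Here
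$$\log(N/D)\le3b+\log(1/\delta)\qquad\text{and}\qquad\sum_{j=1}^b\frac{2}{m_j-1}\le\frac{3\delta}{b}.$$
So the final set has at least $2^{-b}N\exp(-9\delta-3\delta\log(1/\delta))$ vertices. If $b=0$, take the whole vertex set. In either case, we may choose a subset $U$ of size $\lceil(1+\varepsilon/2)S\rceil\le2S$.

On $U$, the odd colours have total average degree at most $2\delta S+2\sum_jm_j\le4\delta S$. Since $|U|\le n_i^{cn_i}$ for every $i$, Theorem~B shows that the $i$th even colour has average degree at most $n_i+n_i^{0.999}$. The average degrees of all the colours sum to $|U|-1$. Therefore
$$(1+\varepsilon/2)S-1\le(1+n_a^{-0.001}+4\delta)S,$$
which is false for small $\delta$. This completes the proof of Theorem~C.\qed

\end{document}
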